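# Taylor's modularity conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** García and Taylor conjectured in 1984 that the interpretability join of two varieties that are not congruence modular is not congruence modular. Opršal proved this when each variety is idempotent or linear. We disprove the conjecture with algebras of sizes 12 and 4. We also construct one non-modular variety whose join with every variety satisfying a nontrivial congruence identity is congruence distributive. On the positive side, we extend Opršal's theorem to varieties whose unary terms are constant or invertible, and we prove his theorem on cube terms for arbitrary varieties. Finally, we show that congruence $n$-permutability is not prime for any $n\ge3$.

## 1. Introduction

The *join* $\mathcal V\vee\mathcal W$ of two varieties has the disjoint union of their signatures and is defined by the identities of both. A property is *prime* if, whenever $\mathcal V\vee\mathcal W$ has it, so does $\mathcal V$ or $\mathcal W$. For varieties, the words *modular*, *distributive* and *$n$-permutable* refer to congruences. A variety is *linear* if it is defined by identities with at most one operation symbol on each side. We treat constants as constant unary operations.

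### Previous results

García and Taylor [GT] conjectured that modularity is prime. Bentz and Sequeira [BS] proved this for linear idempotent varieties, and Barto, Opršal and Pinsker [BOP] for linear varieties. The strongest previous result known to us is Opršal's [O, Theorems 1.2 and 1.4(i)]: the conjecture holds if each of the two varieties is idempotent or linear. The general case is recorded as open in [BGMZ2].

The following is known about related properties.

- Permutability is prime (Tschantz, unpublished; Gyenizse, Maróti and Zádori [GMZ2]).
- Having a Taylor term is prime, and so is satisfying a nontrivial congruence identity (Bodor, Gyenizse, Maróti and Zádori [BGMZ1, BGMZ2]).
- Having an $n$-cube term is prime among idempotent varieties [KS, O], and among varieties that are each idempotent or linear [O].
- For fixed $n$, $n$-permutability is prime among linear varieties [O], but not in general when $n\ge5$ [GMZ1]. This left the cases $n=3,4$ open. A partial result for $n=3$ is in [GMZ3].

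### New results

**Theorem A.** *There are a 12-element algebra $\mathbf M$ and a 4-element idempotent algebra $\mathbf P$, both with non-modular congruence lattices, such that the join of the varieties they generate is distributive. In fact, $\mathsf{HSP}(\mathbf M)\vee\mathcal W$ is distributive for every 4-permutable variety $\mathcal W$.*

Thus the conjecture fails for finitely generated varieties. It also fails when one of the varieties is both linear and idempotent: take the variety defined by the identities (1) below.

**Theorem B.** *There is a finitely presented non-modular variety $\mathcal S$ such that $\mathcal S\vee\mathcal W$ is distributive for every variety $\mathcal W$ that satisfies a nontrivial congruence identity.*

So Opršal's hypothesis cannot be removed, even on one side. It can, however, be weakened. Say that a variety satisfies **(U)** if each unary term $u$ is either *constant*, meaning $u(x)\approx u(y)$, or *invertible*, meaning $u(v(x))\approx v(u(x))\approx x$ for some term $v$. Idempotent varieties satisfy (U). So do the varieties generated by polymorphism algebras of finite cores.

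**Theorem C.** *Suppose that each of $\mathcal V,\mathcal W$ is linear or satisfies* (U). *If $\mathcal V\vee\mathcal W$ is modular, then so is $\mathcal V$ or $\mathcal W$.*

For cube terms no hypothesis is needed.

**Theorem D.** *Let $n\ge2$, and let $\mathcal V,\mathcal W$ be arbitrary varieties. If $\mathcal V\vee\mathcal W$ has an $n$-cube term, then so does $\mathcal V$ or $\mathcal W$.*

The case $n=2$ is the theorem of [GMZ2].

**Theorem E.** *There are two finitely generated varieties, neither of which is $n$-permutable for any $n$, whose join is 3-permutable. Hence $n$-permutability is not prime for any $n\ge3$.*

## 2. A criterion for modularity

A *configuration* consists of an algebra $\mathbf C$, congruences $\alpha,\beta,\gamma$ with $\alpha\wedge\beta\le\gamma\le\alpha$, and elements $a,c$ with $a\mathrel\beta c$. We write $\equiv$ for $\gamma$ and put
$$K=K(a,c)=\{e\in C:\ e\mathrel\alpha a,\ \text{ and } e\mathrel\beta e'\mathrel\gamma c\text{ for some }e'\}.$$
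Note that $a\in K$.

**Lemma 1.** *Suppose that $K\subseteq a/\gamma$ for every configuration in a variety. Then the variety is modular. If it also has a semilattice term, it is distributive.*

*Proof.* In the free algebra on $a,b,c,d$, let
$$\alpha=\mathrm{Cg}\{(a,b),(c,d)\},\qquad \beta=\mathrm{Cg}\{(a,c),(b,d)\},\qquad \gamma=\mathrm{Cg}(c,d)\vee(\alpha\wedge\beta).$$
Day [D] proved that the variety is modular if and only if $(a,b)\in\gamma$. This holds because $b\in K(a,c)$.

Congruence lattices of semilattices are meet-semidistributive [P], so the same is true for algebras with a semilattice term. A modular meet-semidistributive lattice is distributive. ∎

The next lemma is a local form of the "derivative" argument of Dent, Kearnes and Szendrei [DKS].

**Lemma 2.** *The following hold in every configuration.*

(i) *$K$ is closed under each term operation $f$ with $f(a,\dots,a)=a$ and $f(c,\dots,c)=c$.*

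(ii) *Let $T(\bar x;\bar y)$ be a term with $T(a,\dots,a;c,\dots,c)=T(a,\dots,a;a,\dots,a)$. Then $T(\bar e;\bar f)\equiv T(\bar e;\bar f')$ for all tuples $\bar e,\bar f,\bar f'$ from $K$.*

*Proof.* Part (i) is immediate. For (ii), choose $g_l$ with $f_l\mathrel\beta g_l\mathrel\gamma c$. The elements $T(\bar e;\bar f)$ and $T(\bar e;\bar g)$ are $\beta$-related. They are also $\alpha$-related, since
$$T(\bar e;\bar f)\mathrel\alpha T(a,\dots,a;a,\dots,a)=T(a,\dots,a;c,\dots,c)\mathrel\alpha T(\bar e;\bar g).$$
Hence $T(\bar e;\bar f)\equiv T(\bar e;\bar g)\equiv T(\bar e;c,\dots,c)$. The last element does not depend on $\bar f$. ∎

Both counterexamples use the lemma in the same way. One variety supplies operations $h,s$ such that $h(s(x,y))$ does not depend on $y$. The other supplies an idempotent term $t$. Part (ii) then applies to the mixed term $h\big(t(s(x_1,y_1),\dots,s(x_n,y_n))\big)$.

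## 3. Proof of Theorem A

By Hagemann and Mitschke [HaM], a variety is 4-permutable if and only if it has terms satisfying
$$\begin{aligned}
q_1(x,y,y)&\approx x, & q_1(x,x,y)&\approx q_2(x,y,y),\\
q_2(x,x,y)&\approx q_3(x,y,y), & q_3(x,x,y)&\approx y.
\end{aligned}\tag{1}$$
Such terms are idempotent.

### The algebra P

Let $P=\{0,1\}^2$. Call the first coordinate of an element its *flag* and the second its *value*. With $\oplus$ denoting addition modulo 2, define
$$\begin{aligned}
(a,b)+(a',b')&=(a\vee a',\ b\vee b'),\\
(a,b)\cdot(a',b')&=(a\vee a',\ b\wedge b'),\\
p\big((a,b),(a',b'),(a'',b'')\big)&=(a\vee(a'\oplus a''),\ b),\\
m\big((a,b),(a',b'),(a'',b'')\big)&=(a\vee a'\vee a'',\ b\oplus b'\oplus b'').
\end{aligned}$$

Let $\alpha_0$ be equality of flags and $\beta_0$ equality of values. Let $\gamma_0$ be the equivalence whose only nontrivial class is $\{(1,0),(1,1)\}$. All four operations preserve $\alpha_0$ and $\beta_0$. They also preserve $\gamma_0$: if the output has flag 0, then so does every argument on which its value depends.

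We have $\gamma_0\le\alpha_0$ and $\alpha_0\wedge\beta_0=0$. Moreover,
$$(0,0)\mathrel{\beta_0}(1,0)\mathrel{\gamma_0}(1,1)\mathrel{\beta_0}(0,1),\tag{2}$$
and the ends of this chain are related by $\alpha_0$ but not by $\gamma_0$. So $\mathbf P=(P;p,m)$ has a non-modular congruence lattice. It satisfies (1) with $q_1=p$, $q_2=m$ and $q_3(x,y,z)=p(z,y,x)$.

### The algebra M

Let $M$ consist of the pairs $x=(x_1,x_2)\in P^2$ in which the value of $x_1$ is at most the value of $x_2$. Then $|M|=12$. The operations of $\mathbf M$ are $+$ and $p$, acting coordinatewise, together with
$$h_1(x)=(x_1,x_1),\qquad h_2(x)=(x_2,x_2),$$
$$s_1(x,y)=(x_1,\ x_2+y_2),\qquad s_2(x,y)=(x_1\cdot y_1,\ x_2).$$
All of these preserve $M$. Applied coordinatewise, $\alpha_0,\beta_0,\gamma_0$ give congruences of $\mathbf M$. The diagonal copy of (2) shows that these congruences violate the modular law.

Call two elements of $M$ *twins* if they have the same pair of values. Call two terms twins if they evaluate to twins under every assignment in $\mathbf M$. If $f,g$ are twin terms, then $\mathbf M$ satisfies
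$$p(f,f,g)\approx p(g,f,g).\tag{3}$$
Indeed, in each coordinate both sides have the common value of $f$ and $g$ and the join of their flags.

The following facts are read off from the definitions.

- **(M1)** $+$ is a semilattice operation, $s_1$ and $s_2$ are idempotent, and $p(x,y,y)\approx x$.
- **(M2)** $h_ih_j(x)\approx h_j(x)$, $\ h_i(x+y)\approx h_i(x)+h_i(y)$, and $h_is_i(x,y)\approx h_i(x)$.
- **(M3)** The terms $s_1(h_1x,h_1z)$ and $s_2(h_1x+h_1z,\,h_1x)$ are twins.
- **(M4)** The terms $h_1x+h_2x$ and $h_2x$ are twins.
- **(M5)** The term $r(x,y)=s_2(s_1(x,h_2y),h_1y)$ is idempotent and commutative. It evaluates to $(x_1\cdot y_1,\ x_2+y_2)$.

### The join

Let $\mathcal W$ have terms satisfying (1), and consider a configuration in $\mathsf{HSP}(\mathbf M)\vee\mathcal W$. Call an element *diagonal* if both $h_1$ and $h_2$ fix it.

**Claim.** *If $a$ and $c$ are diagonal, then $x\equiv z$ for all diagonal $x,z\in K$.*

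*Proof.* By Lemma 2(i), $K$ is closed under $q_1,q_2,q_3$ and under all operations in the signature of $\mathbf M$.

By Lemma 2(ii), $p(u,v,w)\equiv u$ for $u,v,w\in K$. So by (3), twin terms agree modulo $\gamma$ on $K$. In the same way, $q_1(u,v,w)\equiv u$ and $q_3(u,v,w)\equiv w$. Hence (1) gives
$$q_2(u,v,v)\equiv u,\qquad q_2(u,u,v)\equiv v\qquad(u,v\in K).\tag{4}$$
By (M2) and the idempotence of $q_2$, Lemma 2(ii) also applies to the term on the left below, with $v_1,v_2,v_3$ as the second block of variables. Replacing each $v_l$ by $u_l$, we obtain
$$h_iq_2\big(s_i(u_1,v_1),s_i(u_2,v_2),s_i(u_3,v_3)\big)\equiv h_iq_2(u_1,u_2,u_3)\tag{5}$$
for $i=1,2$ and all $u_l,v_l\in K$.

Put $y=x+z$, which is diagonal. Put $v=s_1(x,z)$ and $w=q_2(x,v,y)$. By (M3), $v\equiv s_2(y,x)$. Since $x=s_i(x,x)$ and $y=s_i(y,y)$, formulas (5) and (4) yield
$$h_1w\equiv h_1q_2(x,x,y)\equiv y,\qquad h_2w\equiv h_2q_2(x,y,y)\equiv x.$$
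Now (M4) gives
$$x+z=y+x\equiv h_1w+h_2w\equiv h_2w\equiv x.$$
By symmetry, $x+z\equiv z$. This proves the claim. ∎

Now let $a,c$ be arbitrary and let $b\in K(a,c)$. For $i=1,2$, the elements $h_ia,h_ib,h_ic$ are diagonal, and $h_ia,h_ib\in K(h_ia,h_ic)$. The claim gives $h_ia\equiv h_ib$. Therefore, by (M5),
$$a=r(a,a)\equiv r(a,b)=r(b,a)\equiv r(b,b)=b.$$
By Lemma 1, the join is distributive. This proves Theorem A. ∎

## 4. Proof of Theorem B

The variety $\mathcal S$ has a binary operation $+$, a ternary operation $s$, and unary operations $h_1,h_2,h_3$. Write $u\le v$ for $u+v=v$. Throughout this section, $\{i,j,k\}=\{1,2,3\}$. The axioms are:

- **(S1)** $+$ is a semilattice operation.
- **(S2)** $h_i(s(x_1,x_2,x_3))\approx x_j+x_k$.
- **(S3)** $h_i(x)\le h_j(x)+h_k(x)$.
- **(S4)** $s(z,x,y)\approx s(x,z,y)\approx s(x,y,z)\approx s(z,z,z)$, where $z$ abbreviates $x+y$.

### The variety is not modular

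Let $\Omega=\{1,2,3\}^{\mathbb N}$. A *line* is a set of three distinct sequences that agree outside a single position. Let $D$ be the family of subsets of $\Omega$ that meet no line in exactly one point. It contains $\emptyset$ and $\Omega$ and is closed under unions.

Let $+$ be union, and put $h_i(X)=\{\sigma:i\sigma\in X\}$, where $i\sigma$ is concatenation. Consider separately the lines that vary in the first position and those that vary in a later one. This shows that $(h_1,h_2,h_3)$ is a bijection from $D$ onto
$$\{(Y_1,Y_2,Y_3)\in D^3:\ Y_i\subseteq Y_j\cup Y_k\text{ for all }i\}.$$
We may therefore define $s(X_1,X_2,X_3)$ as the unique member of $D$ satisfying (S2). Then (S1)–(S3) hold, and (S4) follows by applying each $h_i$. So $\mathbf D\in\mathcal S$.

Every basic operation $f$ of $\mathbf D$ satisfies $f(\bar X\cup\bar Y)=f(\bar X)\cup f(\bar Y)$. Hence $(X,Y)\mapsto(X,X\cup Y)$ is an endomorphism of $\mathbf D^2$. Let $\gamma$ be its kernel, and let $\alpha,\beta$ be the kernels of the first and second projections. Then $\gamma\le\alpha$, $\ \alpha\wedge\beta=0$, and
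$$(\emptyset,\emptyset)\mathrel\beta(\Omega,\emptyset)\mathrel\gamma(\Omega,\Omega)\mathrel\beta(\emptyset,\Omega).$$
The ends are related by $\alpha$ but not by $\gamma$. So $\mathcal S$ is not modular.

### The join

A variety satisfies a nontrivial congruence identity if and only if it has a *Hobby–McKenzie term* ([KK, Theorem 7.15] together with [HoM, Lemma 9.5]). This is an idempotent term $t(x_1,\dots,x_n)$ with the following property. For every nonempty $J\subseteq[n]=\{1,\dots,n\}$, the variety satisfies an identity $t(\bar u)\approx t(\bar v)$, with $\bar u,\bar v\in\{x,y\}^n$, such that $u_l=x$ for all $l\in J$ and $v_l=y$ for some $l\in J$.

Let $t$ be such a term of $\mathcal W$, and consider a configuration in $\mathcal S\vee\mathcal W$. The set $K$ is closed under $+$. So by Lemma 1 it suffices to prove $e_0\equiv e_1$ whenever $e_0\le e_1$ in $K$.

Define terms in three blocks of $n$ variables by
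$$T_i(\bar x_1,\bar x_2,\bar x_3)=h_i\Big(t\big(s(x_{11},x_{21},x_{31}),\dots,s(x_{1n},x_{2n},x_{3n})\big)\Big).$$
Suppose blocks $j$ and $k$ are constantly $a$, and block $i$ is constant. Then $T_i$ takes the value $a$, by (S2) and the idempotence of $t$. By Lemma 2(ii), on arguments from $K$, the term $T_i$ does not depend on block $i$ modulo $\gamma$.

Identify $X\subseteq[n]$ with the tuple that has $e_1$ at the positions in $X$ and $e_0$ elsewhere. Put $\tau_i(X)=T_i(X,X,X)/\gamma$. Replacing $X_i$ by $X_j\cup X_k$ and then using (S4), we get
$$T_i(X_1,X_2,X_3)/\gamma=\tau_i(X_j\cup X_k).$$
Thus (S3) gives, for all $X_1,X_2,X_3\subseteq[n]$,
$$\tau_i(X_j\cup X_k)\le\tau_j(X_i\cup X_k)+\tau_k(X_i\cup X_j).\tag{6}$$
Also $\tau_i(\emptyset)=e_0/\gamma$ and $\tau_i([n])=e_1/\gamma$.

Taking $X_i=X_j=\emptyset$ in (6) gives $\tau_i(X)\le\tau_j(X)+e_0/\gamma$. So the condition $\tau_i(X)\le e_0/\gamma$ does not depend on $i$. Call $X$ *small* if it holds. The empty set is small, and small sets have three further properties.

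1. If $X$ and $Y$ are small, so is $X\cup Y$. Use (6) with $X_i=\emptyset$, $X_j=X$, $X_k=Y$.
2. If $Y$ is small and $X\subseteq Y$, then $X$ is small. Use (6) with $X_i=Y$ and $X_j=X_k=X$.
3. Suppose $\mathcal W$ satisfies $t(\bar u)\approx t(\bar v)$ with $\bar u,\bar v\in\{x,y\}^n$. Let $X$ and $Y$ be the sets of positions of $y$ in $\bar u$ and $\bar v$. Then $X$ is small if and only if $Y$ is. Indeed, substituting $x=s(e_0,e_0,e_0)$ and $y=s(e_1,e_1,e_1)$ gives $\tau_i(X)=\tau_i(Y)$.

By properties 1 and 2, the small sets are exactly the subsets of some $Z\subseteq[n]$. If $J=[n]\setminus Z$ were nonempty, the Hobby–McKenzie identity for $J$ would contradict property 3. So $[n]$ is small, which means $e_1/\gamma\le e_0/\gamma$. Hence $e_0\equiv e_1$. This proves Theorem B. ∎

**Corollary 3.** *Let $\mathcal F$ be a class of varieties that contains all distributive varieties and is properly contained in the class of varieties satisfying a nontrivial congruence identity. Then membership in $\mathcal F$ is not prime.*

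*Proof.* The variety $\mathcal S\vee\mathcal S$ is not modular, since it contains $\mathbf D$ with each operation listed twice. By Theorem B, $\mathcal S$ satisfies no nontrivial congruence identity, so $\mathcal S\notin\mathcal F$. Choose $\mathcal W\notin\mathcal F$ that satisfies one. Then $\mathcal S\vee\mathcal W\in\mathcal F$. ∎

The main theorem of the preprint [BGMZ2] says that satisfying a nontrivial congruence identity is prime. It supplies a converse to Theorem B: $\mathcal S\vee\mathcal W$ is modular only if $\mathcal W$ satisfies such an identity. We do not use this converse.

## 5. Proof of Theorem C

We use two results of Opršal.

- **(O1)** [O, §§3.2 and 4.2] A linear non-modular variety contains an algebra on $\{0,1\}^2$ having the relations $\alpha_0,\beta_0,\gamma_0$ of Section 3 as congruences.
- **(O2)** [O, §4.3] Let $\mathbf E$ be the free algebra on $x,y$ in an idempotent non-modular variety. There are a set $U\subseteq E$ with $x\in U$ and $y\notin U$, and an equivalence $\eta\ne E^2$ on $E$, such that
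$$T_0=\{(a,b,b')\in E^3:\ a\in U\text{ or }b\mathrel\eta b'\}$$
is a subuniverse of $\mathbf E^3$.

A *switch* consists of an algebra $\mathbf F$, a congruence $\rho$, and a subuniverse $T\le\mathbf F^3$ satisfying the following conditions. Here $T_a=\{(b,b'):(a,b,b')\in T\}$, and $a$ is called *full* if $T_a=(a/\rho)^2$.

- Each $T_a$ is an equivalence relation on the class $a/\rho$.
- Non-full elements of the same $\rho$-class have the same relation $T_a$.
- Every $\rho$-class contains a full element, and some element is not full.

**Lemma 4.** *A non-modular variety that is linear or satisfies* (U) *contains a switch.*

*Proof.* In the linear case, take the algebra from (O1) with $\rho$ total. Let $T$ consist of the triples $(a,b,b')$ for which there are $g,g'$ with $a\mathrel{\alpha_0}g$ and $b\mathrel{\beta_0}g\mathrel{\gamma_0}g'\mathrel{\beta_0}b'$. Then $T_a$ is $\beta_0$ if $a$ has flag 0, and is total otherwise.

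Now assume (U). Let $\mathbf F$ be free on $x,y$, let $\pi$ be the endomorphism $t(x,y)\mapsto t(x,x)$, and let $\rho=\ker\pi$. The set $E=\pi^{-1}(x)$ is the two-generated free algebra of the idempotent reduct of the variety. This reduct is non-modular, because Day terms for it would be Day terms for the variety. So (O2) provides a relation $T_0$ on $E$ preserved by all idempotent terms.

If $u=\pi(a)$ is invertible, put $a^\circ=u^{-1}(a)$. This defines a bijection from $\pi^{-1}(u)$ onto $E$. Let $T$ consist of the triples $(a,b,b')$ whose entries have a common image $u$ under $\pi$, where either $u$ is constant, or $u$ is invertible and $(a^\circ,b^\circ,b'^\circ)\in T_0$. The three conditions for a switch are clear. It remains to prove that $T$ is a subuniverse.

Let $f$ be a $k$-ary operation, and let $(a_i,b_i,b_i')\in T$ lie over $u_i$ for $i\le k$. We may assume that $u=f(u_1,\dots,u_k)$ is invertible. Reorder the arguments so that $u_1,\dots,u_l$ are invertible and the others are constant. Then $l\ge1$. For a tuple $\bar d=(d_{l+1},\dots,d_k)$ with $\pi(d_i)=u_i$, define the idempotent term
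$$f_{\bar d}(z_1,\dots,z_l,v,w)=u^{-1}f\big(u_1(z_1),\dots,u_l(z_l),d_{l+1}(v,w),\dots,d_k(v,w)\big).$$
The term $f_{\bar d}(\bar z,v,v)$ depends on neither $v$ nor $\bar d$. Call it $f_0(\bar z)$. It is idempotent too.

Given $\bar e\in E^l$, apply $f_{\bar d}$ to the triples $(y,e_i,e_i)$ for $i\le l$, followed by $(x,x,x)$ and $(x,y,x)$. All of them lie in $T_0$. The result is $(y,f_{\bar d}(\bar e,x,y),f_0(\bar e))$. Since $y\notin U$,
$$f_{\bar d}(\bar e,x,y)\mathrel\eta f_0(\bar e).\tag{7}$$

Next take $\bar d=(a_{l+1},\dots,a_k)$. Apply $f_{\bar d}$ to the triples $(a_i^\circ,b_i^\circ,b_i'^\circ)$ for $i\le l$, followed by $(x,x,x)$ and $(y,x,x)$. This gives
$$\big(f(\bar a)^\circ,\ f_0(b_1^\circ,\dots,b_l^\circ),\ f_0(b_1'^\circ,\dots,b_l'^\circ)\big)\in T_0.$$
By (7), the last two entries are $\eta$-related to $f(\bar b)^\circ$ and $f(\bar b')^\circ$, respectively. Hence $(f(\bar a),f(\bar b),f(\bar b'))\in T$. ∎

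*Proof of Theorem C.* Take a switch and an infinite cardinal $\kappa\ge|F|$. Put $\mathbf L=\mathbf F^\kappa$ and $\lambda=2^\kappa=|L|$. Let
$$\mathbf G\le\mathbf F\times\mathbf L\times\mathbf F\times\mathbf L\times\mathbf F^\kappa$$
consist of the tuples $(i,l,a,m,\bar b)$ in which $i$, $a$ and all entries of $\bar b$ lie in one $\rho$-class. Define three congruences of $\mathbf G$. Each requires two tuples to have the same $(i,l)$. In addition:

- $\alpha$ requires the same $(a,m)$.
- $\beta$ requires $(b_\xi,b'_\xi)\in T_i$ for all $\xi<\kappa$.
- $\gamma$ requires the same $(a,m)$, and $(b_\xi,b'_\xi)\in T_i\circ T_a$ for all $\xi<\kappa$.

The last relation is an equivalence because $T_i$ and $T_a$ are comparable. All three contain $\alpha\wedge\beta$, so they pass to $\mathbf C=\mathbf G/(\alpha\wedge\beta)$.

The set $C$ is a disjoint union of blocks indexed by $(i,l)$. Each block has the form $A\times B$, where
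$$A=(i/\rho)\times L,\qquad B=\big((i/\rho)/T_i\big)^\kappa.$$
On it, $\alpha$ and $\beta$ are the two projection kernels, and $|A|=\lambda$. There are two kinds of block.

- If $i$ is full, then $|B|=1$ and $\gamma$ is equality.
- If $i$ is not full, then $|B|=\lambda$. Let $A'=\{(a,m)\in A:a\text{ is full}\}$. Then $|A'|=|A\setminus A'|=\lambda$, and the nontrivial $\gamma$-classes are the sets $\{e\}\times B$ with $e\in A'$.

Each kind occurs exactly $\lambda$ times. So the relational structure $(C;\alpha,\beta,\gamma)$ is determined up to isomorphism by $\kappa$. Blocks of the second kind violate the modular law.

If $\mathcal V$ and $\mathcal W$ are both non-modular, apply Lemma 4 and this construction to both, with the same $\kappa$. Identify the two relational structures. The two families of operations together form an algebra in $\mathcal V\vee\mathcal W$ with congruences $\alpha,\beta,\gamma$. So the join is not modular. ∎

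## 6. Proof of Theorem D

An *$n$-cube term* is a term that, applied coordinatewise to the tuples of $\{x,y\}^n\setminus\{(y,\dots,y)\}$, returns $(y,\dots,y)$. We use the following theorem of Kearnes and Szendrei [KS, Theorem 2.5].

**(KS)** Let $\mathbf E$ be the free algebra on $x,y$ in an idempotent variety with no $n$-cube term. There are sets $U_1,\dots,U_n\subseteq E$, each containing $x$ but not $y$, such that
$$C=\{\bar e\in E^n:\ e_i\in U_i\text{ for some }i\}$$
is a subuniverse of $\mathbf E^n$.

The coding of functions by their ranges and the final cardinality argument below adapt ideas from [GMZ2].

### Systems and bundles

A *system* $(X_1,\dots,X_n;R)$ consists of nonempty sets $X_i$, its *sorts*, and a relation $R\subseteq\prod X_i$. It is *full* if $R=\prod X_i$. Products, disjoint unions and isomorphisms are taken sort by sort.

A system $\mathbb X$ is an *inflation* of $\mathbb Y$ if there are surjections $\varphi_i:X_i\to Y_i$ under which the relation of $\mathbb X$ is the preimage of that of $\mathbb Y$. A product of inflations is an inflation of the corresponding product.

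A *$\mathcal V$-bundle* consists of algebras $\mathbf X_1,\dots,\mathbf X_n,\mathbf I\in\mathcal V$, surjective homomorphisms $\mathbf X_i\to\mathbf I$, and a subuniverse $R\le\prod\mathbf X_i$ such that the entries of each tuple in $R$ have a common image in $I$. As a system, it is the disjoint union of its *fibres* over the points of $I$. A product of bundles is a bundle, and its fibres are all the products of fibres of the factors.

Suppose that neither $\mathcal V$ nor $\mathcal W$ has an $n$-cube term. Fix an infinite cardinal $\kappa$ that bounds the sizes of their two-generated free algebras.

A *hypergraph* $H$ consists of disjoint sets $\Omega_1,\dots,\Omega_n$ of size at most $\kappa$ and a family of *edges*. An edge is a subset of $\bigcup\Omega_i$ with at most one point in each $\Omega_i$. Empty sets are allowed throughout. Let $\widehat H$ be the system whose sorts are the power sets $\mathcal P(\Omega_i)$, in which $(Y_1,\dots,Y_n)$ is related exactly when $\bigcup Y_i$ contains no edge.

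**Lemma 5.** *For every hypergraph $H$ there is a $\mathcal V$-bundle $\mathbb X_H$ such that:*

(a) *every fibre is an inflation of $\widehat{H'}$ for some hypergraph $H'$;*

(b) *some fibre is an inflation of $\widehat H$;*

(c) *some fibre is full.*

*Proof.* Let $\mathbf F\in\mathcal V$ be free on $x,y$, and define $\pi$ and $E=\pi^{-1}(x)$ as in Section 5. Apply (KS) to the idempotent reduct of $\mathcal V$, and let $S\le\mathbf F^n$ be generated by $C$. Then
$$S\cap E^n=C.$$
Indeed, if $\bar c_1,\dots,\bar c_k\in C$, then $\pi$ sends each entry of $t(\bar c_1,\dots,\bar c_k)$ to $t(x,\dots,x)$. So this tuple lies in $E^n$ only if $t$ is idempotent, and then it lies in $C$.

The base of the bundle is the subalgebra
$$I=\{(c,d,e)\in F^3:\ \pi c=\pi d=\pi e,\ \ (d,e,\dots,e)\in S\}.$$
For $\iota=(c,d,e)\in I$, put
$$D_1(\iota)=\{b:\ \pi b=\pi c,\ (b,e,\dots,e)\in S\},\qquad D_i(\iota)=\{b:\pi b=\pi c\}\quad(i\ge2).$$
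Let $X_i$ consist of the pairs $(\iota,f)$ with $\iota\in I$ and $f:\Omega_i\times\kappa\to D_i(\iota)$. This is a subuniverse of $\mathbf I\times\mathbf F^{\Omega_i\times\kappa}$. It projects onto $I$ because $d\in D_i(\iota)$.

Given $(\iota,f_1),\dots,(\iota,f_n)$ and an edge $\varepsilon$, put
$$Z_i^\varepsilon=\begin{cases}\{c\}&\text{if }\varepsilon\cap\Omega_i=\emptyset,\\ \{d\}\cup\{f_i(\omega,\xi):\xi<\kappa\}&\text{if }\varepsilon\cap\Omega_i=\{\omega\}.\end{cases}$$
Put this tuple in $R$ exactly when $\prod_iZ_i^\varepsilon\subseteq S$ for every edge $\varepsilon$. This is a conjunction of conditions, each saying that a specified tuple of coordinates lies in $S$. So $R$ is a subuniverse, and we have a bundle.

(a) Fix $\iota$. Put $\Omega_i'=\Omega_i\times(D_i(\iota)\setminus\{d\})$ and
$$\varphi_i(f)=\{(\omega,f(\omega,\xi)):\ \omega\in\Omega_i,\ \xi<\kappa,\ f(\omega,\xi)\ne d\}.$$
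Since $|F|\le\kappa$, we have $|\Omega_i'|\le\kappa$, and $\varphi_i$ maps onto $\mathcal P(\Omega_i')$.

Consider an edge $\varepsilon$ of $H$ and a tuple $\bar b\notin S$ such that $b_i=c$ when $\varepsilon$ misses $\Omega_i$, and $b_i\in D_i(\iota)$ otherwise. For each such pair, make
$$\{(\omega,b_i):\ i\le n,\ \omega\in\varepsilon\cap\Omega_i,\ b_i\ne d\}$$
an edge of $H'$. This edge is contained in $\bigcup\varphi_i(f_i)$ exactly when $\bar b\in\prod Z_i^\varepsilon$. So the fibre is an inflation of $\widehat{H'}$.

(b) Take $\iota=(y,x,x)$. Since $n\ge2$, every $D_i(\iota)$ equals $E$. The map
$$\varphi_i(f)=\{\omega:\ f(\omega,\xi)\notin U_i\text{ for some }\xi\}$$
is onto $\mathcal P(\Omega_i)$. We have $\prod Z_i^\varepsilon\not\subseteq C$ exactly when $Z_i^\varepsilon\not\subseteq U_i$ for all $i$. This happens exactly when $\varepsilon\subseteq\bigcup\varphi_i(f_i)$.

(c) Take $\iota=(x,x,y)$. Then $c\in D_1(\iota)=U_1$, so $Z_1^\varepsilon\subseteq U_1$ always. The fibre is full. ∎

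### A common system

Let $\mathcal H$ be a set of representatives of the isomorphism types of hypergraphs, and let $\mu=|\mathcal H|$, an infinite cardinal. Let $\mathcal Q$ be the class of products of at most $\mu$ systems of the form $\widehat H$. Form the $\mathcal V$-bundle
$$\mathbb X=\prod_{H\in\mathcal H}\mathbb X_H^{\,\mu}.$$
By (a), each fibre of $\mathbb X$ is an inflation of a member of $\mathcal Q$. Conversely, each member of $\mathcal Q$ has an inflation among the fibres: choose fibres of type (b) in the required factors and full fibres in all the others. Construct the corresponding bundle for $\mathcal W$.

Choose a cardinal $\nu\ge\kappa$ that bounds the sizes of the sorts of both bundles, and put $\lambda=2^\nu$. The algebra $\mathbf L=\mathbf F^\nu\in\mathcal V$ has size $\lambda$. Replace each sort $\mathbf X_i$ of $\mathbb X$ by $\mathbf X_i\times\mathbf L\times\mathbf L$. Relate a tuple when its first components are related in $\mathbb X$ and its second components are all equal. This relation is a subuniverse.

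The new system is the disjoint union of $\lambda$ copies of $\mathbb Y\times\mathbb L$ for each fibre $\mathbb Y$ of $\mathbb X$, where $\mathbb L$ is the full system with sorts of size $\lambda$. If $\mathbb Y$ is an inflation of $\mathbb Q$, then $\mathbb Y\times\mathbb L\cong\mathbb Q\times\mathbb L$. Indeed, both are inflations of $\mathbb Q$ in which every point has exactly $\lambda$ preimages.

The bundle $\mathbb X$ has at most $\lambda$ fibres. So the new system consists of exactly $\lambda$ copies of each isomorphism type $\mathbb Q\times\mathbb L$ with $\mathbb Q\in\mathcal Q$. The same description applies to the system built from $\mathcal W$, so the two are isomorphic. After identifying them, the sorts are algebras in $\mathcal V\vee\mathcal W$, and the relation is a subuniverse of their product.

Finally, take $H$ with all $|\Omega_i|=1$ and with the single edge $\bigcup\Omega_i$. The relation of $\widehat H$ is $\{0,1\}^n\setminus\{(1,\dots,1)\}$, and our system contains an induced copy of $\widehat H$. An $n$-cube term would generate the missing tuple from the others. Hence $\mathcal V\vee\mathcal W$ has no $n$-cube term. ∎

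## 7. Proof of Theorem E

A variety is $n$-permutable if and only if, for every reflexive compatible binary relation $R$ on any of its members, $R^{-1}$ is contained in the composite of $n-1$ copies of $R$ [HaM]. In particular, a nontrivial compatible partial order rules out $n$-permutability for all $n$.

As in [GMZ1], we use monotone operations on a finite poset. Let $\mathbf N$ be the five-element lattice $M_3=\{0,c_1,c_2,c_3,1\}$ with its operations $\wedge,\vee$, expanded by the constants $c_k$ and the unary operations
$$e_k(v)=\begin{cases}1&\text{if }v\ge c_k,\\0&\text{otherwise}\end{cases}\qquad(k=1,2,3).$$
Let $\mathcal{DL}$ be the variety of distributive lattices, which is generated by the two-element lattice. Both $\mathsf{HSP}(\mathbf N)$ and $\mathcal{DL}$ have nontrivial compatible orders. We show that their join is 3-permutable.

The symbols $\wedge,\vee,\le$ will refer to the signature of $\mathbf N$. From $\mathcal{DL}$ we use only the median term $m$. It is a majority term and satisfies
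$$m(m(a,b,c),d,e)\approx m\big(m(a,d,e),m(b,d,e),c\big).\tag{8}$$
To check this on $\{0,1\}$, note that both sides equal $d$ if $d=e$, and $m(a,b,c)$ otherwise.

Let $\to$ be a reflexive compatible relation on an algebra in the join, and write $\Rightarrow$ for ${\to}\circ{\to}$. Both relations are preserved by all polynomials. Given $x\to z$, we must prove $z\Rightarrow x$.

**Case 1: $x\le z$.** Fix $k$. Put $o=e_k(x)$, $\ i=e_k(z)$, and $a_l=o\vee(i\wedge c_l)$ for $l=1,2,3$. Then
$$a_l\wedge a_{l'}=o,\quad a_l\vee a_{l'}=i\quad(l\ne l'),\qquad e_3(a_3)=i,\qquad e_3(o)=o.$$
These equalities hold because they become identities of $\mathbf N$ when $z$ is written as $x\vee z$. Taking the meet and the join of $o\to i$ with $a_l$ gives $o\to a_l\to i$.

Put $j=m(a_1,a_2,i)$ and $w=m(j,a_3,o)$. We have
$$a_1=m(a_1,o,a_1)\to j,\qquad a_2=m(o,a_2,a_2)\to j.$$
Taking their meet and their join gives $o\to j$ and $i\to j$. Therefore
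$$a_3=o\vee(i\wedge c_3)\to j\vee(j\wedge c_3)=j,$$
and so $a_3=m(a_3,a_3,o)\to w$.

For $l=1,2$, put $b_l=m(a_l,a_3,o)$. Then $b_l\to m(a_l,a_3,a_l)=a_l$ and $b_l\to m(a_l,a_3,a_3)=a_3$. Hence $b_l\to a_l\wedge a_3=o$. By (8),
$$w=m(b_1,b_2,i)\to m(o,o,i)=o.$$
Thus $a_3\Rightarrow o$. Applying $e_3$ gives $e_k(z)\Rightarrow e_k(x)$. This holds for each $k$, and $\mathbf N$ satisfies $v\approx\bigvee_k(c_k\wedge e_k(v))$. So $z\Rightarrow x$.

**Case 2: $x\ge z$.** Apply Case 1 to the converse of $\to$.

**General case.** We have $x\to x\wedge z\to z$. The first two cases give $z\Rightarrow x\wedge z$ and $x\wedge z\Rightarrow x$. Taking the join of these two pairs gives $z\Rightarrow x$. This proves Theorem E. ∎
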